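\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\At}{{\rm At}}
\newcommand{\sib}{\overline{\sigma}}
\newcommand{\so}{\mathfrak{so}}

\title{Two Betti numbers characterize the generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that a hyper-K\"ahler manifold $X$ of any dimension with $b_3(X)\neq0$ and $b_2(X)\geq7$ is a deformation of a generalized Kummer variety. We first use $H^3(X)$ to construct a four-dimensional torus of vector bundles on $X$. We then extract from this family an abelian surface on which a deformation of $X$ parametrizes stable bundles.
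\end{abstract}

\section{Introduction}
Our starting point is the work of O'Grady \cite{ogrady}, Markman \cite{markman} and Voisin \cite{voisin} on the degree $3$ cohomology of (compact, irreducible) hyper-K\"ahler manifolds. The only known examples with $b_3\neq0$ are those of generalized Kummer type, that is, the deformations of Beauville's varieties $K_n(A)$, $n\geq2$ \cite{beauville}. They have $b_2=7$ and $b_3=8$. O'Grady related their intermediate Jacobian $J^3$ to their Kuga-Satake variety, and Markman showed that $J^3$ is parametrized by algebraic cycles. Voisin then obtained the following.

\begin{theo}[Voisin \cite{voisin}]\label{thvoisin}
Let $X$ be a hyper-K\"ahler manifold with $b_3\neq0$.

(1) If $X$ is projective, some simple factor of its Kuga-Satake variety occurs in $J^3(X)$.

(2) One has $b_3\geq2^{\lfloor(b_2-1)/2\rfloor}$, and $b_3\geq2^{b_2/2}$ when $4$ divides $b_2$.

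(3) If $X$ is projective of generalized Kummer type, its Kuga-Satake correspondence is algebraic.
\end{theo}

Thus a manifold with $b_3\neq0$ shares some Hodge theoretic features with the generalized Kummer varieties. We show that, when $b_2\geq7$, it is one of their deformations.

\begin{theo}\label{main}
Let $X$ be a hyper-K\"ahler manifold with $b_3(X)\neq0$ and $b_2(X)\geq7$. Then $X$ is of generalized Kummer type.
\end{theo}

In particular, the equality $(b_2,b_3)=(7,8)$ characterizes this deformation type in every dimension $\geq4$. Combining Theorem \ref{main} with Theorem \ref{thvoisin}, (3), and with \cite{ogrady}, \cite{markman}, we get:

\begin{coro}
Let $X$ be a projective hyper-K\"ahler manifold with $b_3\neq0$ and $b_2\geq7$. Then $J^3(X)$ is a Weil abelian fourfold, the Abel-Jacobi map ${\rm CH}^2(X)_{\rm alg}\rightarrow J^3(X)$ is onto, and the Kuga-Satake correspondence of $X$ is algebraic.
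\end{coro}

By the recent preprints \cite{ff}, \cite{ww}, all powers of such an $X$ also satisfy the Hodge conjecture. One would like to remove the assumption on $b_2$ from Theorem \ref{main}, and we do not know how to do it. For $b_2=6$ our construction yields a two-parameter family of bundles, while the proof needs four parameters. For $b_2\leq5$ it does not start.

In dimension $4$, Guan \cite{guan} proved that our hypotheses force $(b_2,b_3)=(7,8)$. A classification of fourfolds is announced in \cite{baji}, which we have not been able to consult. Fu, Wang and Zheng have shown that $b_2=23$ characterizes the $K3^{[n]}$ type for $n=2,3$ and $n\geq10$ (see \cite{fwz} and its introduction). They reconstruct a surface from a Lagrangian fibration. Our proof uses no Lagrangian fibration and is uniform in $n$.

Let us describe it. Suppose that $X$, of dimension $2n$, is an Albanese fibre of a moduli space of bundles $U_x$ on an abelian surface $A$. For a general translation $\tau$ and $L\in{\rm Pic}^0(A)$, the spaces $\Ext^1(U_x,\tau^*U_x\otimes L)$ form a bundle on $X$ which deforms $T_X\oplus\mathcal O_X^2$. Sheaves of this kind are central in \cite{markman}. We run this construction backwards. In Section \ref{sechr}, we view $H^{2,1}(X)$ as the space of first order deformations of $T_X$ and compute the obstruction. (Its nonvanishing for Kummer fourfolds is due to Bottini \cite{bottini}; see also \cite{gavran}.) In Section \ref{sectorus}, we cancel the obstruction by adding $\mathcal O_X^2$, and get a torus of bundles. In Section \ref{secnahm}, we show that a Fourier transform of this family is a tensor product. One of its two terms is the bundle $U_x$, as we prove in Section \ref{secproof}.

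We rely throughout on Verbitsky's theory of hyperholomorphic bundles \cite{verbbundles}. The idea of letting $X$ parametrize bundles on a moduli space of deformations of $T_X$ is also his \cite{verbsheaves}. The use of the Atiyah class as a Lie bracket comes from Kapranov \cite{kapranov}.

\section{Applications of the Hodge-Riemann relations}\label{sechr}
Let $X$ be hyper-K\"ahler of dimension $2n\geq4$. Let $T$ be its tangent bundle, $q$ its Beauville-Bogomolov form and $\sigma$ a symplectic form with $q(\sigma,\sib)=1$. A K\"ahler class $\omega$ determines a hyper-K\"ahler metric, a twistor line of complex structures, and the $3$-plane $\Pi=\langle{\rm Re}\,\sigma,{\rm Im}\,\sigma,\omega\rangle$. Stability means slope stability.

\subsection{Hyperholomorphic bundles}
A bundle with a unitary connection is hyperholomorphic if its curvature has type $(1,1)$ along the whole twistor line. We recall some facts from \cite{verbbundles}. On a compact manifold with a hyper-K\"ahler metric, such bundles are polystable of slope $0$, and holomorphic maps between them are parallel. Conversely, a stable bundle whose classes $c_1,c_2$ are $SU(2)$-invariant is hyperholomorphic.

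The quaternionic structure identifies $(1,0)$-forms with $(0,1)$-forms, and turns $\partial$ into a second differential $D$ on $A^{0,\bullet}(E)$. The triple $(\overline\partial,D,\sib)$ satisfies the K\"ahler identities, and the spaces of harmonic forms do not depend on the point of the twistor line. Combined with conjugation, this identification gives an antilinear map
$$\Ext^i(E,E')\rightarrow\Ext^i(E',E),\quad\gamma\mapsto\gamma^*,$$
with $\gamma^{**}=(-1)^i\gamma$ and $(\gamma\gamma')^*=(-1)^{ii'}\gamma'^*\gamma^*$. Juxtaposition always denotes the Yoneda product. For $\gamma$ of degree $1$, put
$$l(\gamma)=\gamma\gamma^*,\qquad r(\gamma)=-\gamma^*\gamma.$$
The Hodge-Riemann relations in degree $1$ say that, if $\gamma\neq0$, the common trace of these self-adjoint classes is a positive multiple of $\sib$. In degree $2$, they say that the Hermitian form on $\Ext^2(E,E')$ given by $\tr(\phi\psi^*)=(\phi,\psi)\sib^2$ is positive definite on $\sib\Hom(E,E')$ and negative definite on its orthogonal. The trace being graded symmetric, classes of degree $1$ satisfy
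\begin{equation}\label{cross}
(\gamma\gamma',\gamma\gamma')=-(r(\gamma),l(\gamma')),\qquad(l(\gamma),l(\gamma))=-(r(\gamma),r(\gamma)).
\end{equation}
We call $\phi$ positive, null or negative according to the sign of $(\phi,\phi)$. If $E$ is stable, the form has exactly one positive direction on $\Ext^2(E,E)$.

\begin{lemm}\label{lepos}
Let $0\neq\gamma\in\Ext^1(E,E')$. If $E$ is stable and $\gamma\zeta=0$ for a positive self-adjoint $\zeta\in\Ext^2(E,E)$, then $l(\gamma)$ is positive. Symmetrically, if $E'$ is stable and $\zeta\gamma=0$ for such a class on $E'$, then $r(\gamma)$ is positive.
\end{lemm}
\begin{proof}
In the first case $r(\gamma)$ is nonzero and orthogonal to $\zeta$, hence negative, and (\ref{cross}) applies. The second case is the same.
\end{proof}

\subsection{Degree 3 cohomology and the Atiyah class}
We write $a\cdot b$ for the cup-product. By \cite{ll}, \cite{verbcoh}, the Lie algebra $\so(H^2)=\bigwedge^2H^2$, where $(x\wedge w)y=q(w,y)x-q(x,y)w$, acts on $H^*(X,\mathbb Q)$ by derivations. The element $\sigma\wedge\sib$ acts on $H^{i,j}$ by $(i-j)/2$. There are also commuting operators $\Lambda_w$ of degree $-2$, linear and equivariant in $w\in H^2$, such that
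\begin{equation}\label{llv}
\Lambda_w(x\cdot a)=x\cdot\Lambda_wa+q(w,x)(n-\tfrac k2)a-(x\wedge w)a,\qquad x\in H^2,\ a\in H^k.
\end{equation}
The operator $\Lambda_{\sib}$ is the contraction with $\sigma^{-1}$, and $\Lambda_\sigma$ is its conjugate, so both have order $2$ with respect to the cup-product. Put $\{a,b\}_w=\Lambda_w(a\cdot b)-\Lambda_wa\cdot b-a\cdot\Lambda_wb$.

Let $\beta^t$ denote the adjoint with respect to $\sigma$. Then $\End T=\Omega^2_X\oplus\Sym^2T$, according as $\beta^t=\beta$ or $\beta^t=-\beta$. For $a\in H^{2,i}$ and $b\in H^{2,j}$, seen as classes with values in $\End T$,
\begin{equation}\label{bracket}
\Lambda_{\sib}a=\tfrac12\tr a,\qquad\{a,b\}_{\sib}=-(ab+(-1)^{ij}ba).
\end{equation}
A class $x\in H^{1,1}$ gives $x\in\Ext^1(\mathcal O,T)$ and $x^t\in\Ext^1(T,\mathcal O)$. One has $x^ty=\pm q(x,y)\sib$, and $\alpha x=\pm(\sib\wedge x)\alpha$ for $\alpha\in H^{2,1}$. Computing traces of products, we see that
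\begin{equation}\label{inj}
H^{1,1}\otimes H^{1,1}\rightarrow H^2(\End T),\quad x\otimes y\mapsto xy^t,\quad\text{is injective.}
\end{equation}

The Atiyah class $\At$ of $T$ lies in $H^1(\Sym^3T)$. For $\beta\in H^1(\End T)$, let $\beta_i\At\in H^2(T^{\otimes3})$ be obtained by letting $\beta$ act on the $i$-th factor. By functoriality of Atiyah classes, the contraction of $\At$ with any class in $H^*(T)$ is zero, and $\beta_1\At=\beta^t_2\At$. As an element of $\Ext^1(T\otimes T,T)$, the class $\At$ satisfies the Jacobi identity \cite{kapranov}.

\begin{prop}\label{proat}
One has $H^1(\End T)=H^{2,1}$, and $\alpha_1\At=\alpha_2\At=\alpha_3\At$ for $\alpha\in H^{2,1}$. The map
$$\mu:H^{2,1}\rightarrow H^{2,3},\qquad\mu(\alpha)=\tr(\alpha\At^2)$$
is injective, and is a multiple of $\alpha\mapsto\{\alpha,c_2(X)\}_{\sib}$.
\end{prop}
\begin{proof}
By symmetry, $\beta_i\At=\beta_j^t\At$ for all $i\neq j$. So the three classes $\beta_i\At$ are equal if $\beta^t=\beta$, and they vanish if $\beta^t=-\beta$.

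View $\At$ in $\Ext^1(\Sym^2T,T)$. Both bundles are stable, since the holonomy is $Sp(n)$. Suppose that $\beta\neq0$, $\beta^t=\pm\beta$ and $\beta\At=0$. Transposition exchanges $l=l(\beta)$ and $r(\beta)$, so both are null by (\ref{cross}). The class $\zeta=l\otimes1+1\otimes l$ on $\Sym^2T$ is then positive, because
$$\tr\zeta^2=(2n+2)\tr l^2+(\tr l)^2.$$
As $\At\,\zeta=0$, Lemma \ref{lepos} shows that $l(\At)$ is positive. But it is orthogonal to the nonzero null class $r(\beta)$, which is absurd. Hence $H^1(\Sym^2T)=0$, and $\alpha\At\neq0$ for $0\neq\alpha\in H^{2,1}$.

The class $c=\tr\At^2\in H^{2,2}$ is a nonzero multiple of $c_2(X)$, and also of $l(\At)$ since the curvature is real. Moving $\alpha$ from one index to another gives $\mu(\alpha)=\pm\alpha c$ and $\alpha c=c\alpha$. By (\ref{bracket}), $\mu$ is a multiple of $\{\,\cdot\,,c\}_{\sib}$. If $\alpha c=0$, then $\alpha\At$ is null by (\ref{cross}), hence zero as $\Hom(\Sym^2T,T)=0$. So $\alpha=0$.
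\end{proof}

\subsection{The square of a class of type $(2,1)$}
Assume $b_2\geq6$ and let $W\subset H^2(X,\mathbb R)$ be a $6$-dimensional space containing $\Pi$. As $H^3$ has Hodge level $1$, it is a sum of half-spin representations of $\so(W)\cong\mathfrak{sl}_4(\mathbb R)$. Let $S\subset H^3(X,\mathbb R)$ be one of them, and fix an equivariant isomorphism $\bigwedge^2S=W$. Choose bases $e_1,e_2$ of $S^{2,1}$ and $e_3,e_4$ of $S^{1,2}$ with $e_{12}=\sigma$ and $e_{34}=\sib$, where $e_{ij}=e_i\wedge e_j$. Define $\lambda$ by $\Lambda_\sigma(e_1\cdot e_2)=\lambda\sigma^2\in H^{4,0}$.

\begin{prop}\label{prosquare}
The number $\lambda$ is real and nonzero, and for $x=e_{13}$, $y=e_{14}$,
$$e_1^2=\pm\lambda(xy^t-yx^t),\qquad e_1x=e_1y=0.$$
\end{prop}
\begin{proof}
For $j=3,4$, inspection of the action on $\bigwedge^2S$ gives
\begin{equation}\label{cliff}
(\sib\wedge e_{2j})e_1=e_j,\qquad(\sib\wedge e_{1j})e_2=-e_j,\qquad(\sib\wedge e_{1j})e_1=0.
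\end{equation}
In particular $e_1x=e_1y=0$.

Let $m:W=\bigwedge^2S\rightarrow H^6$ be the cup-product. On traceless symmetric tensors, the equivariant map $w\otimes z\mapsto\Lambda_wm(z)$ is determined by its value at $\sigma\otimes\sigma$. Hence $\lambda$ is real and
\begin{equation}\label{decomp}
\Lambda_wm(z)=\lambda\,w\cdot z+q(w,z)\eta_0+\eta(w\wedge z),
\end{equation}
with $\eta_0\in H^4$ invariant and $\eta:\so(W)\rightarrow H^4$ equivariant. Put $\xi=\Lambda_{\sib}m(\sigma)$, which is $e_2e_1-e_1e_2$ by (\ref{bracket}). From $\Lambda_\sigma\Lambda_{\sib}\xi=\lambda\Lambda_{\sib}^2\sigma^2=2n(n-1)\lambda$ we get
\begin{equation}\label{trace}
-\tr(e_1e_2)=\Lambda_{\sib}\xi=2(n-1)\lambda\sib.
\end{equation}
Up to a scalar on each $H^{i,j}$, the map $*$ is conjugation followed by an element of $\exp\so(\Pi)$, so it preserves $S_{\mathbb C}$. We may therefore take $e_2\in\mathbb Ce_1^*$ and $e_4\in\mathbb Ce_3^*$ without changing the statement. Then (\ref{trace}) shows that $\lambda\neq0$. After rescaling we assume $\lambda=1$.

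Let $\pi:H^3\rightarrow S$ be the projection which is orthogonal for the Hodge metric. It is $\so(W)$-equivariant, since $\Pi\subset W$.

\begin{claim}\label{clcomp}
One has $\pi\Lambda_\sigma\Lambda_{\sib}(\xi\cdot e_1)=2n(n-2)e_1$.
\end{claim}
\begin{proof}
For $n=2$ this holds because $H^7=0$, so let $n\geq3$. For $u,v\in W$ and $c\in S$, equivariance gives $\pi\Lambda_u\Lambda_v(\eta_0\cdot c)=k_0q(u,v)c$ for a constant $k_0$. The space of equivariant maps $\Sym^2W\otimes\so(W)\rightarrow\End S$ has the basis $q(u,v)M$, $u\wedge Mv+v\wedge Mu$, where $M\in\so(W)$. If $M\omega=0$, then $\int\eta(M)\cdot m(z)\cdot\omega^{2n-5}=0$ for all $z$, because the adjoint representation of $\so_5$ does not occur in $W$. By the Lefschetz decomposition, this means that $\pi\Lambda_\omega^2(\eta(M)\cdot c)=0$. Thus, for a constant $k$,
$$\pi\Lambda_u\Lambda_v(\eta(M)\cdot c)=k(u\wedge Mv+v\wedge Mu)c.$$
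Using (\ref{llv}), (\ref{cliff}) and (\ref{decomp}), we find
\begin{align*}
\pi\Lambda_\sigma\Lambda_{\sib}(\Lambda_{\sib}m(e_{12})\cdot e_1)&=((n-1)(n-2)+k_0+k)e_1,\\
\pi\Lambda_\sigma\Lambda_{\sib}(\Lambda_{\sib}m(e_{12})\cdot e_3)&=((n-1)(n-2)+k_0-k)e_3,\\
\pi\Lambda_\sigma\Lambda_{\sib}(\Lambda_{\sib}m(e_{23})\cdot e_1)&=(n-2-k)e_3,\\
\pi\Lambda_{\sib}^2(\Lambda_\sigma m(e_{12})\cdot e_3)&=2(n-1)(n-2)e_3,\\
\pi\Lambda_{\sib}^2(\Lambda_\sigma m(e_{23})\cdot e_1)&=2(n-2-k)e_3.
\end{align*}
The third and fifth lines also hold with $(e_{31},e_2)$ in place of $(e_{23},e_1)$. For $w=\sigma$ or $\sib$, the operator $\Lambda_w$ has order $2$ and kills $H^3$, so $\Lambda_w(e_1\cdot e_2\cdot e_3)$ is the cyclic sum of $\Lambda_wm(e_{12})\cdot e_3$. We can thus compute $\pi\Lambda_\sigma\Lambda_{\sib}^2(e_1\cdot e_2\cdot e_3)$ in two ways:
$$(n+1)(n-2)+k_0-3k=2(n+1)(n-2)-4k.$$
Hence $k_0+k=(n+1)(n-2)$, and the first line gives the claim.
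\end{proof}

Let $\theta=\{\xi,e_1\}_{\sib}=e_1^2e_2-e_2e_1^2\in H^{2,3}$. By Claim \ref{clcomp} and (\ref{trace}),
$$\pi\Lambda_\sigma\theta=(2n(n-2)-2(n-1)^2)e_1=-2e_1.$$
Write $\theta=\sib\cdot\theta_1+\theta'$ with $\Lambda_\sigma\theta'=0$. Then $\pi\theta_1=-\frac2{n-1}e_1$ and $\sib^{n-2}\cdot\theta'=0$. Therefore
$$2\tr(e_1^2e_2^2)=\tr(\theta e_2)=-\tfrac2{n-1}\sib\tr(e_1e_2)=4\sib^2.$$
Let $\psi=xy^t-yx^t$, and define $\psi'$ in the same way from $e_{23},e_{24}$. Then $\tr(\psi\psi')=\pm2\sib^2$. By (\ref{cliff}) and the equality $\Lambda_{\sib}m(e_{34})=\sib^2$, the traces $\tr(e_1^2\psi')$ and $\tr(\psi e_2^2)$ are also $\pm2\sib^2$. Now $e_2^2$ and $\psi'$ are multiples of $(e_1^2)^*$ and $\psi^*$. So $e_1^2$ and $\psi$ achieve equality in the Cauchy-Schwarz inequality in the negative definite space $H^2(\Sym^2T)$. They are proportional, and pairing with $\psi'$ shows that the ratio is $\pm1$.
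\end{proof}

\begin{coro}\label{cobetti}
If $b_3\neq0$ and $b_2\geq7$, then $b_2=7$, the space $H^3(X,\mathbb Q)$ is the $8$-dimensional spin representation, and $q$ has Witt index $3$ over $\mathbb Q$.
\end{coro}
\begin{proof}
Suppose that $H^3$ contains $S\otimes M$ with $\dim M=2$. Proposition \ref{prosquare} gives $(s\otimes m)^2=\lambda(m)\psi(s)$ for $s\in S^{2,1}$, where $\psi\neq0$ and $\lambda$ is a definite quadratic form on $M$. Take $m\in M_{\mathbb C}$ nonzero and isotropic, and let $\beta=s\otimes m$. Then $\beta^2=0$, so the null classes $l(\beta)$, $r(\beta)$ are orthogonal, hence equal. This says that $s\otimes m$ anticommutes with $s^*\otimes\overline m$. By polarization in $s$, it anticommutes with $s\otimes\overline m$, which contradicts $\lambda(m,\overline m)\neq0$.

So each half-spin representation occurs at most once, and $b_3\leq8$. Theorem \ref{thvoisin}, (2) now gives $b_2=7$ and $b_3=8$. By Meyer's theorem, $q$ is the sum of two hyperbolic planes and a ternary form. The latter is isotropic, because the spin representation is defined over $\mathbb Q$ and so the even Clifford algebra is split.
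\end{proof}

\section{A torus of vector bundles}\label{sectorus}
From now on $X$ is as in Theorem \ref{main}. Consider the equivariant map $H^2\otimes H^3\rightarrow H^5$, $w\otimes a\mapsto\{a,c_2(X)\}_w$. It kills $\sib\otimes H^{1,2}$, since $\At$ kills $H^2(T)$. So it kills the $48$-dimensional irreducible summand. By Proposition \ref{proat}, its image is a rational copy of the spin representation, whose $(2,3)$-part is $\mu(H^{2,1})$. Let $J\subset J^5(X)$ be the corresponding complex torus, of dimension $4$.

Let $F=T\oplus\mathcal O^2$. For a deformation $E$ of $F$, let $\Phi(E)\in J^5(X)$ be the difference of the Deligne classes $c_3(E)-c_3(F)$. If $E$ is hyperholomorphic, $\Phi(E)$ is the harmonic projection of a Chern-Simons form. As a point of $H^5(X,\mathbb R)/H^5(X,\mathbb Z)$, it is thus constant along the twistor line.

\subsection{The local family}
The map $(x,\alpha)\mapsto\alpha x$ is the Clifford multiplication for $\so(H^{1,1})=\so_5$. For $0\neq\alpha\in H^{2,1}$, its kernel is an isotropic plane of $H^{1,1}$, with a Pl\"ucker vector $p(\alpha)\neq0$ which is quadratic in $\alpha$. Using (\ref{inj}), Proposition \ref{prosquare} says that $\alpha^2\in\mathbb C^*p(\alpha)$ when $\alpha$ belongs to one of the planes $S^{2,1}$. Under ${\rm Spin}(\Pi^\perp)=SU(2)\times SU(2)$ we have $H^{2,1}=\mathbb C^2\oplus\mathbb C^2$, and these planes are the graphs of the elements of $SU(2)$. Their union is Zariski dense, so $\alpha^2$ is a fixed nonzero multiple of $p(\alpha)$. Thus the kernel has a basis $x,y$ with $\alpha^2=yx^t-xy^t$, and
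$$\widehat\alpha=\begin{pmatrix}\alpha&x&y\\y^t&0&0\\-x^t&0&0\end{pmatrix}\in H^1(\End F)\quad\text{satisfies}\quad\widehat\alpha^2=0.$$
Locally on $\mathbb P(H^{2,1})$, we take $x,y$ holomorphic and homogeneous of degree $1$ in $\alpha$. Different choices are conjugate under ${\rm Aut}\,F$.

We now apply the usual formality argument (compare \cite{gm}, \cite{verbbundles}). Represent $\widehat\alpha$ by a harmonic form and, for small $\alpha$, solve Kuranishi's equation $a=\widehat\alpha-\overline\partial^*G(a\wedge a)$, where $G$ is the Green operator. Order by order, $a\wedge a$ and $a-\widehat\alpha$ are $D$-exact. So the obstruction vanishes, and $\overline\partial+a$ defines a bundle $E_\alpha$. Let $V'$ be a tensor product of such bundles and their duals, and let $V$ be the corresponding tensor construction on $F$. There are maps of complexes, compatible with products,
\begin{equation}\label{formal}
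(A^{0,\bullet}(V),\overline\partial+a)\longleftarrow(\ker D,\overline\partial+a)\longrightarrow(H^\bullet(V),\widehat\alpha),
\end{equation}
where $a$ and $\widehat\alpha$ stand for the sums of the actions on all factors. The cokernel of the first map and the kernel of the second are isomorphic to $({\rm Im}\,D,\overline\partial+a)$. This complex is contractible for $a=0$ by the $D\overline\partial$-lemma, hence also for small $a$. So the right hand complex computes $H^\bullet(V')$.

\begin{prop}\label{prolocal}
Let $\alpha,\alpha'$ be small, with $\alpha,\alpha',\alpha+\alpha'$ nonzero.

(1) $E_\alpha$ is stable and $h^1(\End E_\alpha)=4$.

(2) $\Phi(E_\alpha)=\exp(c\,\mu(\alpha))\in J$, for a constant $c\neq0$.

(3) For general $\alpha,\alpha'$, the bundles $E_\alpha\otimes E_{\alpha'}$ and $E_\alpha^\vee\otimes E_{\alpha'}$ are stable.

(4) The class $\At$ induces nonzero classes $\gamma_{\alpha,\alpha'}\in\Ext^1(E_\alpha\otimes E_{\alpha'},E_{\alpha+\alpha'})$, which are symmetric and satisfy the Jacobi identity.
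\end{prop}
\begin{proof}
(1) As $x,y$ are independent, $\widehat\alpha$ preserves no proper direct summand of $F$. It is thus a stable point for ${\rm Aut}\,F/\mathbb C^*$, and this is equivalent to the stability of the small deformation $E_\alpha$ by \cite{bs}. Consider a $1$-cocycle of $(H^\bullet(\End F),\widehat\alpha)$. By Proposition \ref{proat}, after subtracting a tangent vector to our family we may assume that its $\End T$ entry is zero. By (\ref{inj}), it is then a first order deformation of the factorization of the rank $2$ tensor $x\otimes y-y\otimes x$ through $\mathbb C^2$. So it is the coboundary of an element of $\End\mathcal O^2$. Coboundaries have no $\End T$ entry, so $h^1=4$.

(2) Along the ray $s\widehat\alpha$, the derivative of $\Phi$ is a universal multiple of the class of $\tr(\dot a\wedge(\Theta+\nabla^{1,0}a)^2)\in A^{0,3}(\Omega^2_X)$, where $\Theta$ is the curvature of $F$. Cartan's formula reads $\nabla^{1,0}=D\iota+\iota D$ for a contraction $\iota$, so $\nabla^{1,0}a$ is $D$-exact. The form is therefore $D$-closed, with the same harmonic projection as $\tr(\widehat\alpha\wedge\Theta^2)$. Its class is $\mu(\alpha)$.

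(3) These bundles are hyperholomorphic, so it suffices to prove that they are simple. In general $x,y,x',y'$ are independent. A $0$-cocycle of (\ref{formal}) must then commute, on each of the two factors separately, with the coefficients of $x$ and $y$ in $\widehat\alpha$, namely
$$\begin{pmatrix}0&v&0\\0&0&0\\-v^t&0&0\end{pmatrix},\qquad\begin{pmatrix}0&0&v\\v^t&0&0\\0&0&0\end{pmatrix},\qquad v\in T.$$
These matrices act irreducibly on each fibre of $F$, so the cocycle is a scalar.

(4) Extend $\At$ by zero to a class in $\Ext^1(F\otimes F,F)$. It is killed by the entries coming from $H^{1,1}$, and $(\alpha+\alpha')_1\At=\alpha_2\At+\alpha'_3\At$. So it is a cocycle. It is not a coboundary, since coboundaries have no component in $H^1(\Sym^3T)$. Its identities persist because (\ref{formal}) respects products.
\end{proof}

\subsection{The global family}
The $3$-planes of the hyper-K\"ahler metrics on deformations of $X$ fill an open set of the Grassmannian. We fix a metric whose $3$-plane $\Pi_0$ is very general. Along its twistor line, the Picard number is at most $1$ and the projective structures are dense.

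We will use the following remark. Let $Y\subset J^k$ be a closed subset which is algebraic for all these projective structures. Its smooth part has quaternionic tangent spaces, hence is totally geodesic. So $Y$ is a finite union of translates of subtori invariant under $\so(\Pi_0)$, and thus under $\so(H^2)$, as $\Pi_0$ is very general. The spin representation being absolutely irreducible, these subtori are cut out by integral linear equations $\sum m_i\chi_i=0$. In particular, if $k=1$ and $Y\neq J$, then $Y$ is finite.

\begin{prop}\label{proglobal}
There are an isogeny $N\rightarrow J$, a finite set $Z\subset N$ containing $0$, and stable hyperholomorphic bundles $E_\chi$, $\chi\in N\setminus Z$, with the following properties for each complex structure of the twistor line.

(1) The $E_\chi$ form a holomorphic bundle $\mathcal E$ on $X\times(N\setminus Z)$ with trivial determinant, which is everywhere a universal deformation. The point $\Phi(E_\chi)$ is the image of $\chi$. In linear coordinates near $0$, this is the family $E_\alpha$.

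(2) Let $V_\chi$, $\chi\in N^k$, be a tensor product of bundles $E_{\ell(\chi)}$ and their duals, for some nonzero integral linear forms $\ell$. The numbers $h^i(X,V_\chi)$ are defined and constant outside finitely many translates of subtori $\{\sum m_i\chi_i=0\}$.
\end{prop}
\begin{proof}
Among the gauge classes of irreducible hyperholomorphic connections on $F$, consider those which have $h^1(\End)=4$ and near which $\Phi$ is a homeomorphism onto an open set of $J$. By Proposition \ref{prolocal}, the $E_\alpha$ belong to this set. Let $\mathcal M$ be the connected component containing them. It does not depend on the complex structure. For each structure, it is a smooth open subset of the moduli space of stable bundles, and for a projective one it is quasi-projective and $\Phi:\mathcal M\rightarrow J$ is an \'etale morphism.

By the remark, the set of points of $J$ with fewer preimages than the general point is finite. Over its complement, $\Phi$ is a finite connected covering, hence the restriction of an isogeny $N\rightarrow J$. The $E_\alpha$ give a section over a punctured neighbourhood of $0$, which by continuity is the same for all complex structures. We take its centre as the origin of $N$.

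The obstruction to a universal bundle with trivial determinant lies in $H^2(N\setminus Z,\mathbb Z/(2n+2))=H^2(N,\mathbb Z/(2n+2))$. We kill it by pulling back under multiplication by $2n+2$. This proves (1). For (2), apply the remark to the closures of the jump loci.
\end{proof}

\section{The Nahm transform}\label{secnahm}
\subsection{Restriction to a two-dimensional subtorus}\label{secsub}
Let $W=\delta^\perp\subset H^2(X,\mathbb Q)$ be a sum of three hyperbolic planes, with $\delta$ integral and primitive. By Corollary \ref{cobetti} and the density of $SO(H^2_{\mathbb Q})$ in $SO(H^2_{\mathbb R})$, such spaces are dense among those of signature $(3,3)$. We take $\delta$ almost orthogonal to $\Pi_0$, with $q(\delta)\ll0$.

Give $X$ a complex structure of the twistor line for which $\delta$ has type $(1,1)$. The orthogonal projection $\omega\in W_{\mathbb R}$ of its K\"ahler class $\omega_0$ is still K\"ahler, because the twistor line is compact and the K\"ahler condition is open. \emph{From now on we use the metric defined by $\omega$.} Since $\Pi_0$ is very general, the Hodge group of $H^2$ is $SO(W)$, and the new plane $\Pi$ is very general in $W_{\mathbb R}$. In particular ${\rm Pic}\,X=\mathbb Z\delta$ and all sheaves have degree $0$. So $X$ contains no divisor, and every torsion free sheaf is semistable.

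The bundle $E_\chi$ has no subsheaf of intermediate rank. Indeed, a saturated one would have $c_1=k\delta$, with $k\neq0$ by $\omega_0$-stability. The Bogomolov inequality \cite{bandosiu} for the subsheaf and the quotient would give
$$(2n+2)\int c_2(X)\cdot\omega^{2n-2}\geq-\int\delta^2\cdot\omega^{2n-2}.$$
By the Fujiki relations, this bounds $|q(\delta)|$ by a constant depending only on the deformation type, contrary to our choice.

Under ${\rm Spin}(W)=SL_4$, the space $H_1(N,\mathbb Q)$ is the sum of the two half-spin representations. One of them defines a $2$-dimensional subtorus $P\subset N$, with a flat hyper-K\"ahler structure given by $\Pi$. Put $A={\rm Pic}^0(P)$. The tori $P^k$ and $A$ have trivial N\'eron-Severi group, and all Hodge classes on $X\times P$ are $SU(2)$-invariant. If $t+P$ misses $Z$, let $\mathcal E^t$ be the bundle on $X\times P$ obtained by restricting $\mathcal E$ to $X\times(t+P)$. It has no subsheaf of intermediate rank, so it is hyperholomorphic. Note that a general coset of $P^k$ in $N^k$ misses the exceptional set of Proposition \ref{proglobal}, (2).

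\subsection{Holonomy of families of instantons}
The next lemma is a variant of \cite{bbh}.
\begin{lemm}\label{ledirect}
Let $M,Y$ carry hyper-K\"ahler metrics, with $M$ compact, and let $V$ be hyperholomorphic on $M\times Y$. If all the numbers $h^i(M,V_y)$ are constant, the direct images $R^ip_{Y*}V$ are hyperholomorphic.
\end{lemm}
\begin{proof}
The bundle of fibrewise harmonic forms, its $L^2$ metric and its projected connection do not depend on the complex structure. For each structure, this connection is the Chern connection of the direct image.
\end{proof}

We denote by $X^0\subset X$ the complement of a proper analytic subset, which we allow to grow. As this subset has codimension at least $2$, $X^0$ is simply connected and Hartogs' theorem applies. Let $B$ be a hyperholomorphic bundle on $X^0\times A$, with curvature $\Theta$. Its restrictions $B_x$ to the tori $x\times A$ are anti-self-dual. We call \emph{factor} of $B$ a minimal nonzero semisimple ideal of its holonomy algebra which is invariant under the holonomy group. After complexification, a factor is an irreducible parallel subbundle of $\End B$. We say that it is \emph{moving} if the mixed curvature, namely the part of $\Theta$ in $T^*X\otimes T^*A$, has a nonzero component in it.

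\begin{lemm}\label{lehol}
(1) Where $h^0(B_x)$ is minimal, the spaces $H^0(B_x)$ span a parallel subbundle of $B$. It is killed by $\Theta(u,\cdot)$ for all $u$ tangent to $A$.

(2) The component of $\Theta$ in the centre of the holonomy algebra is pulled back from $X^0$.

(3) Let $\mathfrak h$ be a moving factor. The Kodaira-Spencer map $T_xX\oplus T_0A\rightarrow H^1(A,\mathfrak h_x)$, where $A$ acts by translations, is injective for every $x\in X^0$. Moreover $H^0(\mathfrak h_x)=0$ for general $x$, and $c_2(\mathfrak h_x)\geq2n+2$.
\end{lemm}
\begin{proof}
For a real vector $v\in T_xX$, let $\kappa(v)$ be the restriction of $\iota_v\Theta$ to $x\times A$. It solves the linearized anti-self-duality equation. As $\kappa$ is quaternion linear, so do the images of $\kappa(v)$ under all the complex structures. Hence $\kappa(v)$ is also coclosed.

(1) Let $s$ be a local section which is parallel along the tori. The form $d_A\nabla_vs=-\kappa(v)s$ on $A$ is exact and coclosed, hence zero. Both assertions follow.

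(2) On a finite cover of $A$, the weight spaces of the centre are parallel subbundles. Their determinants are flat along the tori, since ${\rm NS}=0$. The resulting holomorphic maps from $X^0$ to ${\rm Pic}^0$ are constant, so the mixed curvature of these determinants vanishes too.

(3) The subbundle of $\mathfrak h$ given by (1) is killed by the mixed curvature, so it is zero. Thus $h^1(\mathfrak h_x)=c_2(\mathfrak h_x)$ for general $x$. Consider the family of translates of the $\mathfrak h_x$, parametrized by $X^0\times A$. The Serre duality pairing of Kodaira-Spencer classes is a holomorphic $2$-form on $X^0\times A$, so it equals $c\sigma+c'\sigma_A$ for constants $c,c'$. On a pair $(v,jv)$, with $j$ a suitable unit quaternion, it is a nonzero multiple of the squared norm of the $\mathfrak h$-component of $\kappa(v)$. Hence $c\neq0$. It follows that $c_2(\mathfrak h_x)>0$, so $\mathfrak h_x$ is not flat, and $c'\neq0$ for the same reason. The form is nondegenerate, which proves the injectivity and the inequality.
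\end{proof}

The lemma applies equally to $P$ and to finite covers of $A$.

\begin{lemm}\label{lestable}
The bundle $\mathcal E^t_x$ on $P$ is stable for general $x$. One can choose $W$ so that $\nu:=c_2(\mathcal E^t_x)$ is arbitrarily large.
\end{lemm}
\begin{proof}
By Lemma \ref{lehol}, (1), the traceless endomorphisms of the $\mathcal E_x^t$ form a bundle on $X^0$ which is a parallel summand of $\End_0E_\chi$ for every $\chi\in t+P$. But $E_\chi\otimes E_{\chi'}$ is simple for general $\chi,\chi'\in t+P$, by Propositions \ref{prolocal}, (3) and \ref{proglobal}, (2). So this bundle is zero. In particular $\nu>0$.

The number $\nu$ is the integral over $P$ of a constant $4$-form on $N$, which represents $c_2(\mathcal E_x)\in H^4(N\setminus Z)=H^4(N)$ and does not depend on $W$. Thus $\nu/{\rm vol}(P)$, for a fixed flat metric on $N$, is continuous in $W$. It is bounded below by a positive constant near a first choice of $W$. There are infinitely many choices nearby, and only finitely many subtori of bounded volume.
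\end{proof}

We fix $W$ so that
\begin{equation}\label{large}
\nu>(2n+2)^4\deg(N\rightarrow J).
\end{equation}
Recall that the Fourier-Mukai, or Nahm, transform is an equivalence between anti-self-dual bundles without flat summand on $P$ and on $A$. When $c_1=0$, it exchanges the rank and $c_2$ (see \cite{mukai}, \cite[Section 3.2]{dk}). By Lemmas \ref{ledirect} and \ref{lestable}, the transform of $\mathcal E^t$ is a hyperholomorphic bundle $B^t$ of rank $\nu$ on $X^0\times A$. Each $B^t_x$ is stable, with $c_2=2n+2$. Twisting $\mathcal E^t$ by a flat line bundle on $P$ translates $B^t$, and conversely.

We make two observations. First, $B^t$ has a moving factor. Otherwise its mixed curvature would vanish, by Lemma \ref{lehol}, (2). Then $\mathcal E^t_x$ would not depend on $x$, and $E_t$ would be a sum of line bundles on $X^0$. Second, the operators $\Theta(u,\cdot)$, $u\in TA$, have a nonzero component in every factor. Otherwise, by the Bianchi identity, the curvature of that factor in the directions of $X$ would give nonscalar endomorphisms of $B^t_x$.

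\subsection{Existence of two moving factors}
\begin{theo}\label{thtwo}
For some $t$, the bundle $B^t$ has at least two moving factors.
\end{theo}
We will deduce this from the next proposition.

\begin{prop}\label{protriangle}
Let $t,t'\in N$ be small and general. After suitable translations of $B^t$ and $B^{t'}$, every factor of one of the bundles $B^t,B^{t'},B^{t+t'}$ is isomorphic to a factor of one of the other two.
\end{prop}
\begin{proof}
Put $R(\chi,\chi')=\Ext^1(E_\chi\otimes E_{\chi'},E_{\chi+\chi'})$. Given $\chi_1,\chi_2,\chi_3$, we abbreviate $\chi_{12}=\chi_1+\chi_2$, $E_{12}=E_{\chi_{12}}$, and so on.

\begin{claim}\label{clzero}
For general $\chi_1,\chi_2,\chi_3$, the product of nonzero classes $\gamma\in R(\chi_1,\chi_2)$ and $\gamma'\in R(\chi_{12},\chi_3)$ is nonzero.
\end{claim}
\begin{proof}
The family $E_{\chi_1+s}\otimes E_{\chi_2-s}$ has a $4$-dimensional space of Kodaira-Spencer classes $\kappa=\kappa_1\otimes1-1\otimes\kappa_2$. As the dimensions of the Ext groups are locally constant, $\gamma\kappa=0$. The bundles $E_i$ are unobstructed, so classes in $H^1(\End E_i)$ anticommute. Hence $l(\kappa)=r(\kappa)$, and this class is null by (\ref{cross}).

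Choose independent $\kappa,\kappa'$ with $\tr(\kappa\kappa')=0$. The component of $\kappa\kappa'$ in $\End_0E_1\otimes\End_0E_2$ is $\kappa_1'\otimes\kappa_2-\kappa_1\otimes\kappa_2'$, which is nonzero by the trace argument used for (\ref{inj}). So $\kappa\kappa'$ is negative, and by (\ref{cross}) the class $l(\kappa)+l(\kappa')$ is positive. As $E_1\otimes E_2$ is stable, Lemma \ref{lepos} shows that $l(\gamma)$ is positive.

View $\gamma'$ in $\Ext^1(E_{12},E_3^\vee\otimes E_{123})$. The same argument, applied to $E_{\chi_3+s}^\vee\otimes E_{\chi_{123}+s}$, shows that $r(\gamma')$ is positive. Two positive classes on the stable bundle $E_{12}$ are not orthogonal, so $\gamma'\gamma\neq0$ by (\ref{cross}).
\end{proof}

By Lemma \ref{ledirect}, the spaces $R(\chi,\chi')$ form a hyperholomorphic bundle $R$ on $(t,t')+P^2$.

\begin{claim}\label{clflat}
Every simple ideal of the holonomy algebra of $R$ kills $\gamma_{t,t'}$.
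\end{claim}
\begin{proof}
Say that a simple ideal \emph{depends only on} a linear form $\ell$ if its component of the curvature is annihilated by the vectors tangent to $\ker\ell$. We work on the coset of $P^3$ through a small general point $(\chi_1,\chi_2,\chi_3)$. The product maps
$$R(\chi_{12},\chi_3)\otimes R(\chi_1,\chi_2)\rightarrow\Ext^2(E_1\otimes E_2\otimes E_3,E_{123})$$
and their cyclic permutations are holomorphic maps between hyperholomorphic bundles, hence are parallel. Let $\mathfrak h$ be a simple ideal of the joint holonomy algebra of all these bundles. Put $\gamma=\gamma_{\chi_1,\chi_2}$ and $\gamma'=\gamma_{\chi_{12},\chi_3}$.

Suppose that $\mathfrak h$ acts trivially on the four bundles
\begin{equation}\label{four}
R(\chi_2,\chi_3),\quad R(\chi_{23},\chi_1),\quad R(\chi_3,\chi_1),\quad R(\chi_{13},\chi_2).
\end{equation}
By the Jacobi identity, it kills $\gamma'\gamma$. Decompose $\gamma$ and $\gamma'$ into eigenvectors of a Hermitian element of $\mathfrak h_{\mathbb C}$. By Claim \ref{clzero}, the two largest eigenvalues have sum $0$, and so have the two smallest. So $\gamma$ and $\gamma'$ are eigenvectors of every such element, and $\mathfrak h$ kills both.

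Thus, if $\mathfrak h$ does not kill $\gamma$, it acts nontrivially on $R(\chi_1,\chi_2)$ and on one of the bundles (\ref{four}). Its curvature is pulled back by both of the corresponding maps to $P^2$, so it depends only on $\chi_1$ or only on $\chi_2$. Likewise, if it does not kill $\gamma'$, it depends only on $\chi_3$ or only on $\chi_{123}$.

Apply this with $(t,t')$ in the role of $(\chi_1,\chi_2)$, of $(\chi_{12},\chi_3)$ and, by symmetry, of $(\chi_3,\chi_{12})$. For each pair among the forms $\chi,\chi',\chi+\chi'$, an ideal which does not kill $\gamma_{t,t'}$ depends only on one member of the pair. So it has this property for two independent forms. Its curvature is then zero, contradicting the Ambrose-Singer theorem.
\end{proof}

The invariants of the semisimple part thus form a nonzero parallel subbundle of $R$ with abelian holonomy algebra. As ${\rm NS}(P^2)=0$, it is flat, by the argument of Lemma \ref{lehol}, (2). So it contains a flat line bundle, which we may assume trivial after twisting $\mathcal E^t$ and $\mathcal E^{t'}$. Let
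$$V=\mathcal Hom(p_1^*\mathcal E^t\otimes p_2^*\mathcal E^{t'},(p_1+p_2)^*\mathcal E^{t+t'})$$
on $X\times P^2$. By stability, its direct image on $P^2$ vanishes. Hence $H^1(X\times P^2,V)=H^0(P^2,R)\neq0$, and this group injects into $H^1(X^0\times P^2,V)$.

The Fourier transform turns convolution into tensor product \cite{mukai}. This gives
$$H^i(P^2,V_x)\cong\Ext^{i-1}(B^t_x\otimes B_x^{t'},B_x^{t+t'});$$
the dimensions can be computed at a projective point of the twistor line. By the Leray spectral sequence over $X^0$, we get $\Hom(B^t_x\otimes B_x^{t'},B_x^{t+t'})\neq0$ for general $x$.

By Lemma \ref{lehol}, (1) and the second observation above, every factor of $B^t\oplus B^{t'}\oplus B^{t+t'}$ kills these homomorphisms. If a factor acted on only one of the three bundles, it would therefore have invariants in that bundle. They would form a proper nonzero parallel subbundle, which is impossible.
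\end{proof}

\begin{proof}[Proof of Theorem \ref{thtwo}]
Suppose that each $B^t$ has a single moving factor $\mathfrak m^t$. The three moving factors in Proposition \ref{protriangle} are then isomorphic. Fix an integer $M$, take $t_0$ and $s$ small and general, and put $t_k=t_0+ks$ for $0\leq k\leq M$. We apply the proposition to the triples $(t_k,s,t_{k+1})$. It allows us to translate each $B^{t_k}$ so that $\mathfrak m^{t_k}\cong\mathfrak m^s$. With this normalization, the translations occurring in the proposition belong to the group $K$ of translations preserving $\mathfrak m^s$.

The group $K$ is killed by the positive integer $c_2(\mathfrak m^s_x)\leq2\nu(2n+2)$, as one sees by taking the determinant of the Nahm transform of $\mathfrak m_x^s$. By induction on $k$, every factor of $B^{t_k}$ is a $K$-translate of a factor of $B^{t_0}$ or of $B^s$. So the semisimple part $\mathfrak g$ of the holonomy algebra of $\bigoplus_kB^{t_k}$ has dimension bounded in terms of $\nu$ and $n$ alone. The number of its representations of dimension $\nu$ is bounded in the same way.

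For $M$ large, we thus find $k\neq l$ with $\mathcal Hom_{\mathfrak g}(B^{t_k},B^{t_l})\neq0$. By Lemma \ref{lehol}, (2), the curvature of this bundle is pulled back from $X^0$. Hence there is a flat line bundle $L$ on $A$ such that $B^{t_k}_x\otimes L\cong B^{t_l}_x$ for all $x\in X^0$. Inverting the transform, we find $u\in P$ such that $E_{t_k+u}$ and $E_{t_l}$ differ on $X^0$ by a line bundle. This line bundle is torsion, hence trivial, and $E_{t_k+u}\cong E_{t_l}$ by Hartogs' theorem. Applying $\Phi$ gives $(k-l)s\in P+\ker(N\rightarrow J)$, which is false for general $s$.
\end{proof}

\section{Identification with a moduli space of sheaves}\label{secproof}
\begin{proof}[Proof of Theorem \ref{main}]
Let $B=B^t$ have two moving factors $\mathfrak m,\mathfrak m'$. The holonomy group permutes the $\mathfrak m$-isotypic components of $B$ transitively, through $\pi_1(X^0\times A)=\pi_1(A)$. So $B=f_*B'$, where $f:A'\rightarrow A$ is an isogeny and $B'$ is $\mathfrak m$-isotypic. Then
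$$\End B'=\mathcal U\otimes\mathcal U',$$
where $\mathcal U$ is the parallel bundle of matrix algebras generated by $\mathfrak m$, and $\mathcal U'$ is its commutant. Let $r^2,r'^2$ be their ranks. As $\mathfrak m$ and $\mathfrak m'$ have no invariants in $B$, each of $\mathcal U,\mathcal U'$ contains a moving factor of $B'$.

\begin{claim}\label{clrank}
One has $c_2(\mathcal U_x)=c_2(\mathcal U'_x)=2n+2$ and $r=r'>(2n+2)^2$. The traceless part of $\mathcal U$ is a moving factor.
\end{claim}
\begin{proof}
By Lemma \ref{lehol}, (3), both second Chern numbers are at least $2n+2$. Since $c_2(B'_x)=-\chi(B_x)=2n+2$, we also have
$$2rr'(2n+2)=c_2(\End B'_x)=r'^2c_2(\mathcal U_x)+r^2c_2(\mathcal U'_x).$$
This forces the stated equalities. It also shows that the orthogonal complement in $\mathcal U$ of a moving factor $\mathfrak h$ is flat along $A'$. As $\mathfrak h_x$ is not flat, $\mathfrak h$ acts trivially on this complement. So $\mathfrak h$ is an ideal of $\mathfrak{sl}_r$, and equals it.

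For each of the $\deg f$ flat line bundles $L$ with $f^*L$ trivial, we have $B\otimes L\cong B$. As in the proof of Theorem \ref{thtwo}, the corresponding points of $P$ lie in $\ker(N\rightarrow J)$. Since $\nu=r^2\deg f$, the bound on $r$ follows from (\ref{large}).
\end{proof}

\begin{claim}
The bundle $\mathcal U$ extends to a hyperholomorphic bundle of matrix algebras on $X\times A'$.
\end{claim}
\begin{proof}
It suffices to show that no $\mathcal E^t_x$, $x\in X$, has a flat summand. Indeed $B$ is then defined on $X\times A$, with the same holonomy. Let $x_k\in X^0$ tend to $x$. A bubble in a sequence of anti-self-dual $PU(r)$-connections carries at least $2r$ units of $c_2$ of the adjoint bundle. As $2r>2n+2$, the sequences $\mathcal U_{x_k}$ and $\mathcal U'_{x_k}$ do not bubble. So the curvatures of the $B_{x_k}$ are bounded, and by Uhlenbeck's theorem \cite[Section 4.4]{dk} a subsequence converges smoothly, modulo gauge, to an anti-self-dual bundle $B_\infty$.

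The inverse transforms converge away from the finitely many points of $P$ given by the flat summands of $B_\infty$. Outside these points, $\mathcal E^t_x$ is therefore isomorphic, with its connection, to the transform of the nonflat part of $B_\infty$. The latter has no flat summand.
\end{proof}

The topological class of $\mathcal U_x$ in $H^2(A',\mathbb Z/r)$ has an integral lift $\xi$ with $\xi^2>0$. We now move along the twistor line of $\Pi$ to the complex structure for which $\xi$ is positive of type $(1,1)$. This replaces $X$ by a deformation. The torus $A'$ becomes an abelian surface, of Picard number $1$ since $\Pi$ is very general in $W_{\mathbb R}$. Fix a line bundle with class $\xi$. Locally on $X$, we can write $\mathcal U=\End U$, where the $U_x$ are polystable bundles having this determinant. The choice is unique up to $r$-torsion line bundles on $A'$, so it can be made consistently over the simply connected manifold $X$. The Mukai vector $v=(r,\xi,\chi)$ of $U_x$ satisfies
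$$v^2=\xi^2-2r\chi=c_2(\mathcal U_x)=2n+2.$$

Each $U_x$ is Gieseker polystable. To see this, write $(r,\xi)=k(r_0,\xi_0)$ with $(r_0,\xi_0)$ primitive. Then $k$ divides $v^2$, so $r_0>v^2$ by Claim \ref{clrank}. The stable summands of $U_x$ have vectors $v_i=(k_ir_0,k_i\xi_0,\chi_i)$ with $v_i^2\geq0$, and
$$2\langle v_i,v_j\rangle=\frac{k_j}{k_i}v_i^2+\frac{k_i}{k_j}v_j^2\geq\Big|\frac{k_j}{k_i}v_i^2-\frac{k_i}{k_j}v_j^2\Big|=2r_0|k_j\chi_i-k_i\chi_j|.$$
As $\langle v_i,v_j\rangle\leq v^2<r_0$, all the $v_i$ are proportional.

We thus get a holomorphic map $\varphi:X\rightarrow K_v$ to an Albanese fibre of the moduli space of Gieseker semistable sheaves on $A'$. We use the following facts from \cite{yoshioka}, \cite{pr} and \cite[Sections 4 and 5]{mrs}. The variety $K_v$ is normal and irreducible, of dimension $v^2-2=2n$, and its smooth locus is the stable locus $K^s_v$. It is smooth exactly when $v$ is primitive, and it is then of generalized Kummer type. The open set $K_v^s$ is simply connected, unless $v=2w$ with $w^2=2$. In that case its fundamental group is $\mathbb Z/2$, and its double cover is birational to a manifold of $K3^{[3]}$ type.

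By Lemma \ref{lehol}, (3), the Kodaira-Spencer map of the family $U_x$ is injective at every point. As the $U_x$ are polystable, $\varphi$ contracts no curve. So it is finite and surjective, and it is \'etale over $K^s_v$. Since $b_2(X)=7$, the manifold $X$ is not birational to one of $K3^{[3]}$ type. Hence $\varphi$ has degree $1$, and is an isomorphism. Then $K_v$ is smooth, and $X$ is of generalized Kummer type.
\end{proof}

\begin{thebibliography}{99}
\bibitem{baji} B. Baji. Classification of compact hyper-K\"ahler fourfolds, preprint (2026).
\bibitem{bandosiu} S. Bando, Y.-T. Siu. Stable sheaves and Einstein-Hermitian metrics, in \emph{Geometry and analysis on complex manifolds}, World Scientific (1994).
\bibitem{bbh} C. Bartocci, U. Bruzzo, D. Hern\'andez Ruip\'erez. A hyperk\"ahler Fourier transform, Differential Geom. Appl. 8 (1998).
\bibitem{beauville} A. Beauville. Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983).
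\bibitem{bottini} A. Bottini. The tangent bundle of a generalized Kummer fourfold is obstructed, arXiv:2608.24860.
\bibitem{bs} N. Buchdahl, G. Schumacher. Polystable bundles and representations of their automorphisms, Complex Manifolds 9 (2022); see arXiv:2002.03548.
\bibitem{dk} S. Donaldson, P. Kronheimer. \emph{The geometry of four-manifolds}, Oxford University Press (1990).
\bibitem{ff} S. Floccari, L. Fu. On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type of dimension divisible by four, arXiv:2610.31740.
\bibitem{fwz} J. Fu, S. Wang, Z. Zheng. The second Betti number of hyperk\"ahler manifolds in high dimensions, arXiv:2612.20935.
\bibitem{gavran} V. Gavran. Tangent bundle of a manifold of $K3^{[2]}$-type is rigid, arXiv:2103.13522.
\bibitem{gm} W. Goldman, J. Millson. The deformation theory of representations of fundamental groups of compact K\"ahler manifolds, Publ. Math. IH\'ES 67 (1988).
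\bibitem{guan} D. Guan. On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four, Math. Res. Lett. 8 (2001).
\bibitem{kapranov} M. Kapranov. Rozansky-Witten invariants via Atiyah classes, Compositio Math. 115 (1999).
\bibitem{ll} E. Looijenga, V. Lunts. A Lie algebra attached to a projective variety, Invent. Math. 129 (1997).
\bibitem{markman} E. Markman. The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians, J. Eur. Math. Soc. 25 (2023).
\bibitem{mrs} G. Mongardi, A. Rapagnetta, G. Sacc\`a. The Hodge diamond of O'Grady's six-dimensional example, Compositio Math. 154 (2018).
\bibitem{mukai} S. Mukai. Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. 81 (1981).
\bibitem{ogrady} K. O'Grady. Compact tori associated to hyperk\"ahler manifolds of Kummer type, Int. Math. Res. Not. (2021).
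\bibitem{pr} A. Perego, A. Rapagnetta. Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces, Algebr. Geom. 10 (2023).
\bibitem{verbbundles} M. Verbitsky. Hyperholomorphic bundles over a hyperk\"ahler manifold, J. Algebraic Geom. 5 (1996).
\bibitem{verbcoh} M. Verbitsky. Cohomology of compact hyperk\"ahler manifolds and its applications, Geom. Funct. Anal. 6 (1996).
\bibitem{verbsheaves} M. Verbitsky. Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds, arXiv:alg-geom/9712012.
\bibitem{voisin} C. Voisin. Footnotes to papers of O'Grady and Markman, Math. Z. 300 (2022); arXiv:2106.06979.
\bibitem{ww} X. Wen, Y. Wen. On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type: the remaining cases, arXiv:2612.01140.
\bibitem{yoshioka} K. Yoshioka. Moduli spaces of stable sheaves on abelian surfaces, Math. Ann. 321 (2001).
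\end{thebibliography}
\end{document}
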